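\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{ass}{Assumption}

\newcommand\bC{{\mathbb C}}
\newcommand\bE{{\mathbb E}}
\newcommand\bN{{\mathbb N}}
\newcommand\bP{{\mathbb P}}
\newcommand\bR{{\mathbb R}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\cA{{\mathcal A}}
\newcommand\cB{{\mathcal B}}
\newcommand\cC{{\mathcal C}}
\newcommand\cD{{\mathcal D}}
\newcommand\cE{{\mathcal E}}
\newcommand\cF{{\mathcal F}}
\newcommand\cG{{\mathcal G}}
\newcommand\cH{{\mathcal H}}
\newcommand\cO{{\mathcal O}}
\newcommand\cP{{\mathcal P}}
\newcommand\cS{{\mathcal S}}
\newcommand\fP{{\mathbf P}}
\newcommand\fE{{\mathbf E}}
\newcommand\sP{{\mathsf P}}
\newcommand\sE{{\mathsf E}}
\newcommand\sM{{\mathsf M}}
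\newcommand\Id{{\mathbf 1}}
\newcommand\vf{\varphi}
\newcommand\ve{\varepsilon}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\area{\operatorname{area}}
\newcommand\Av{\operatorname{Av}}
\newcommand\err{\operatorname{err}}

\title{Ohm's law for the random Lorentz gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study a particle moving among randomly placed convex scatterers in the plane,
driven by a small constant field and kept at unit speed by a Gaussian thermostat. The
scatterers have fixed size, finite horizon and a finite range of dependence; the
disorder need not be small. We prove that, for almost all configurations and initial
conditions, the particle reaches a steady state with a deterministic nonzero current.
The current obeys Ohm's law, with conductivity given by the Einstein relation.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
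Transport in a disordered medium is commonly modelled by a random walk in a random
environment, and much work has gone into replacing the noise in this picture by
deterministic chaos. In the work of Dolgopyat and Liverani \cite{DL} the environment
evolves deterministically, but the particle still tosses coins and feels the medium
only weakly. In the mechanical systems behind such models nothing is random except
the initial data. The oldest of them is the Lorentz gas, a point particle bouncing
among fixed convex scatterers, which was proposed to explain the conductivity of
metals.

For periodic scatterers with finite horizon the explanation is available. The motion
is diffusive \cite{BS}, and Chernov, Eyink, Lebowitz and Sinai \cite{CELS} showed that
a small electric field, together with a Gaussian thermostat, produces a steady current
satisfying Ohm's law and the Einstein relation. The proofs pass to a rapidly mixing
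billiard on a torus, and this is impossible without periodicity. The literature on
non-periodic gases at fixed density deals with zero field: it covers local
perturbations \cite{DSV}, recurrence and ergodic properties \cite{Le,CL}, and loss of
memory in simplified models \cite{AL,DeL1} (see \cite{DeL2} for a recent review). The
Einstein relation in a static random medium is delicate even for stochastic dynamics.
A version in which the field vanishes as the observation time grows is due to Lebowitz
and Rost \cite{LR}. The statement about the steady current was obtained much later, for
reversible diffusions \cite{GMP} and random conductances \cite{GGN}, by means of
Girsanov's formula and regeneration times.

Here we prove that the random Lorentz gas has a steady current $J(E)$ in each small
field $E$, and that
\[
J(E)=DE+o(|E|),
\]
where $D>0$ is the diffusion matrix at zero field. Time goes to infinity first and the
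field goes to zero afterwards. There is no low density limit, and the scatterers need
not be close to a periodic array. To our knowledge neither the existence of the current
nor its linear response was known for a disordered gas. We also show that every
configuration with bounded geometry, random or not, conducts: its current is of the
exact order $|E|$. We do not treat infinite horizon or higher dimensions, and we obtain
no rate for the error term.

There is no Girsanov formula for a billiard, and the proof never compares trajectories
in different fields over a long time. We first describe the motion, exactly, by a Markov
chain. The chain is not reversible, but time reversal of the mechanics forces its
current to depend only on the gradient of its density. Since the entropy production
equals the work done by the field, this gradient is of order $|E|$. Divided by $|E|$ and
seen from the particle, it converges to the gradient of a harmonic function, whose
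current is computed by the Green--Kubo formula.

Several tools are borrowed. Magnets and coupling come from \cite{Yo,CD,CM}, and the
idea of turning a coupling into exact renewals appears in \cite{Ko}. The conformal
description of the thermostat is due to Wojtkowski \cite{Wo}. Our use of time reversal
is modelled on walks with a cycle representation \cite{DK}, and the resolvent argument
is that of \cite{KV,KLO}. Absolute continuity on half-spaces was used for laws of
large numbers in \cite{RA}.

Section \ref{sec:model} describes the model and states the results; the main one
(Theorem \ref{thm:main}) is reduced there to Propositions \ref{prop:steady} and
\ref{prop:response}. The Markov chain is built in Section \ref{sec:renewal}, the only
place where the geometry of billiards is used. Section \ref{sec:steady} deals with a
fixed field and Section \ref{sec:einstein} with the limit $E\to0$.

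\begin{conv}
The letters $C$ and $c$ stand for positive constants, and $\theta$ for a constant in
$(0,1)$, which depend only on the number $K$ in the Assumptions below and may change
from line to line. In particular they depend neither on the configuration nor on the
field. Other dependencies are shown by subscripts. The constants $C_0,C_1$ keep their
values. The threshold $\eta_0$ for the field depends only on $K$ and will be decreased
finitely many times.
\end{conv}

\section{Model and Results}\label{sec:model}
A \emph{table} is a locally finite family $\omega$ of disjoint compact convex subsets
of $\bR^2$, the scatterers. We fix $K\ge2$ and consider only tables satisfying the next
two assumptions.

\begin{ass}[\emph{Geometry}]\label{ass:geom}
The boundaries of the scatterers are $\cC^3$. Their curvature $\kappa$ satisfies
$K^{-1}\le\kappa\le K$ and $|\kappa'|\le K$. Distinct scatterers are at distance at
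least $K^{-1}$.
\end{ass}

\begin{ass}[\emph{Finite horizon}]\label{ass:horizon}
Each segment of length $K$ contains a point which lies in a scatterer, at distance at
least $K^{-1}$ from its boundary.
\end{ass}

Let $E\in\bR^2$ and $\eta=|E|$. The particle is reflected elastically by the
scatterers, and between collisions
\begin{equation}\label{eq:motion}
\ddot q=E-(E\cdot\dot q)\,\dot q,\qquad |\dot q|=1 .
\end{equation}
Let $M$ be the space of collisions, with the usual coordinates $x=(r,\vf)$: arclength
along the boundary, and angle of the outgoing velocity with the normal. Let $T$ be the
collision map. The vector field \eqref{eq:motion} has divergence $-E\cdot\dot q$ on the
unit tangent bundle, so $T$ preserves the infinite measure
\[
d\mu=e^{E\cdot q}\,d\mu_0,\qquad d\mu_0=\cos\vf\,dr\,d\vf .
\]

Multiplying the unit of length by an integer, and changing $K$ accordingly, we may
suppose that each square $v+[0,1)^2$, $v\in\bZ^2$, contains the barycentre of a
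scatterer. Let $M_v$ be the set of collisions with the scatterers whose barycentres lie
in this square, and put $z(x)=v$ for $x\in M_v$. We call $(z(T^nx))_{n\ge0}$ the
\emph{itinerary} of $x$, and we set $\Delta=z\circ T-z$. Let $\mu[v_0,\dots,v_n]$ be the
measure of the points whose itinerary starts with the word $v_0,\dots,v_n$. The
involution $\vf\mapsto-\vf$ preserves $\mu$ and conjugates $T$ to $T^{-1}$. Hence
\begin{equation}\label{eq:reversal}
\mu[v_0,\dots,v_n]=\mu[v_n,\dots,v_0].
\end{equation}

\subsection{The itinerary as a Markov chain}
By a \emph{leaf} we mean a maximal homogeneous stable manifold (see Section
\ref{sec:facts}). Almost every point lies on a leaf, and $T^n$ maps leaves into leaves
and contracts them exponentially. A \emph{leaf function} is a measurable function
constant on the leaves. The functions $z\circ T^n$, $n\ge0$, are examples.

A \emph{network} consists of the following data. There is a set of \emph{states}
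$\cA\subset\bZ^2\times\{1,\dots,C\}$ containing all the points $(v,1)$, which we
identify with $v$. We write $z(a)$ for the first component of $a$, and $a\sim b$ if
$|z(a)-z(b)|\le1$. A \emph{piece} from $a$ to $b$ is a list
\[
\alpha=(a,b;v_0,\dots,v_l),\qquad l\ge1,\quad v_0=z(a),\quad v_l=z(b),\quad
|v_{k+1}-v_k|\le C .
\]
In a sum over $\alpha$ the symbols $a,b,l,v_k$ refer to $\alpha$. Finally, for each
state $a$ there are a weight $\pi_a$ and a probability distribution $(p_\alpha)$ on the
pieces from $a$. We put $w_\alpha=\pi_ap_\alpha$, and we let $p(a,b)$ be the sum of
$p_\alpha$ over the pieces from $a$ to $b$.

\begin{thm}\label{thm:renewal}
For each table and each $|E|\le\eta_0$ there is a network, depending measurably on the
table, with the following properties.
\begin{enumerate}[(a)]
\item $\sum_{\alpha\text{ from }a}p_\alpha e^{cl}\le C$ for each $a$.
\item $c\le\pi_ae^{-E\cdot z(a)}\le C$ and $\sum_a\pi_ap(a,b)=\pi_b$.
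\item If $a\sim b$, there are states $a=a_0,\dots,a_n=b$, $n\le C$, such that
$p(a_j,a_{j+1})+p(a_{j+1},a_j)\ge c$ for all $j<n$.
\item For each $a$ there is a joint law $\fP_a$ of a leaf and of a piece from $a$, with
marginals $Q_a$ and $(p_\alpha)$. If $x$ lies on the leaf then $z(T^kx)=v_k$ for
$k\le l$ and, given the piece, the leaf of $T^lx$ has law $Q_b$. For each leaf function
$f\ge0$,
\begin{equation}\label{eq:lift}
\int f\,d\mu=\sum_a\pi_a\,\fE_a\sum_{k<l}f(T^kx).
\end{equation}
\item Let $x$ be distributed according to the normalized restriction of $\mu$ to some
$M_v$. On a larger probability space there are a filtration $(\cF_k)$, adapted times
$n_0<n_1<\cdots$ and adapted states $Y_k$ such that $e^{cn_0}$ has mean at most $C$, the
itinerary up to time $n_k$ is $\cF_k$-measurable, and $x$ is $\cF_\infty$-measurable.
Given $\cF_k$, the leaf of $T^{n_k}x$ and the piece
$(Y_k,Y_{k+1};z(T^{n_k}x),\dots,z(T^{n_{k+1}}x))$ have law $\fP_{Y_k}$.
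\end{enumerate}
\end{thm}
Theorem \ref{thm:renewal} is proved in Section \ref{sec:renewal}. By (e), $(Y_k)$ is a
Markov chain with transition probabilities $p$. We write $\fP$ for the probability in
(e) when $v=0$, and we use $\fP_a$ also for the chain started at $a$. We make no claim
that the network is continuous in $E$, or that it depends locally on the table.

\subsection{Conduction in an arbitrary table}
\begin{thm}\label{thm:every}
For each table, each $0<|E|\le\eta_0$ and Lebesgue almost all initial conditions,
\[
\liminf_{t\to\infty}\frac{E\cdot q(t)}t\ge c|E|^2,\qquad
\limsup_{t\to\infty}\frac{|q(t)|}t\le C|E| .
\]
\end{thm}
The proof is in Section \ref{sec:entropy}.

\subsection{Main result: Ohm's law and the Einstein relation}
Now let the table be random, with law $\bP$ and expectation $\bE$.

\begin{ass}[\emph{Disorder}]\label{ass:disorder}
The law $\bP$ is invariant under the translations of $\bZ^2$. The families of
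scatterers with barycentres in two Borel sets at distance greater than $K$ are
independent.
\end{ass}

For instance, one may place independent and identically distributed patterns of
scatterers in the squares of a lattice, subject only to Assumptions \ref{ass:geom} and
\ref{ass:horizon}.

A \emph{local observable} is a function $\psi(\omega,x)=\Psi(\omega,x,Tx)$, where
$\Psi(\omega,x,x')$ is bounded, measurable and invariant under simultaneous
translations by $\bZ^2$, depends only on the scatterers within a fixed distance of $x$,
and is uniformly continuous in $(x,x')$, uniformly in $\omega$. The equilibrium average
of a translation invariant function $\psi$ is
\[
\la\psi\ra_0=\frac1{\bar\mu}\,\bE\int_{M_0}\psi\,d\mu_0,\qquad \bar\mu=\bE\,\mu_0(M_0),
\]
where $T$ is taken at zero field; it is invariant under $T$. Let $\bar\tau$ be the
equilibrium average of the free flight time, and $q_n$ the position at the $n$th
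collision.

\begin{thm}\label{thm:main}
Under Assumptions \ref{ass:geom}, \ref{ass:horizon} and \ref{ass:disorder} the
following holds.
\begin{enumerate}[(a)]
\item Let $0<|E|\le\eta_0$. There are a non-random vector $J(E)\ne0$ and, for each local
observable $\psi$, a non-random number $\la\psi\ra_E$ such that
\[
\frac{q(t)}t\to J(E),\qquad \frac1n\sum_{j<n}\psi(\omega,T^jx)\to\la\psi\ra_E
\]
for $\bP$ almost all tables and Lebesgue almost all initial conditions. Moreover
$\la\psi\ra_E\to\la\psi\ra_0$ as $E\to0$.
\item At zero field the diffusion matrix
\[
D=\lim_{n\to\infty}\frac{\la(q_n-q_0)\otimes(q_n-q_0)\ra_0}{2n\bar\tau}
\]
exists and is positive definite.
\item $J(E)=DE+o(|E|)$ as $E\to0$.
\end{enumerate}
\end{thm}

The theorem rests on two statements, proved in Sections \ref{sec:steady} and
\ref{sec:einstein} respectively.

\begin{prop}\label{prop:steady}
For $0<|E|\le\eta_0$ the time averages of each local observable $\psi$ converge almost
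surely to a constant $\la\psi\ra_E$.
\end{prop}

\begin{prop}\label{prop:response}
For each local observable, $\la\psi\ra_E\to\la\psi\ra_0$ as $E\to0$. The limit
$D_*=\lim_n(2n)^{-1}\la(q_n-q_0)\otimes(q_n-q_0)\ra_0$ exists, and
$\la\Delta\ra_E=D_*E+o(|E|)$.
\end{prop}

\begin{proof}[\bfseries Proof of Theorem \ref{thm:main}]
The components of $\Delta$ are local observables. So is the flight time $\tau_E$, which
is a smooth function of $q_1-q_0$ and equals $|q_1-q_0|+\cO(\eta)$. Since
$|q_n-z(T^nx)|\le C$, Proposition \ref{prop:steady} gives
$q(t)/t\to J(E)=\la\Delta\ra_E/\la\tau_E\ra_E$. By Proposition \ref{prop:response},
applied to $|q_1-q_0|$, the denominator tends to $\bar\tau$. Thus (c) holds with
$D=D_*/\bar\tau$. Theorem \ref{thm:every} gives $E\cdot J(E)\ge c|E|^2$, so $J(E)\ne0$
and $D\ge c$.
\end{proof}

\section{Proofs: Renewal}\label{sec:renewal}
In this section the table and the field are fixed, and we prove Theorem
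\ref{thm:renewal}.

\subsection{Standard facts}\label{sec:facts}
Identify $\bR^2$ with $\bC$. For $E\neq0$ the map $y\mapsto e^{\bar Ey}/\bar E$ is
conformal, has dilation $e^{E\cdot y}$ and sends the solutions of \eqref{eq:motion} to
straight lines \cite{Wo}.\footnote{If $E=(\eta,0)$ and $\dot q=(\cos\chi,\sin\chi)$, then
$\dot\chi=-\eta\sin\chi$. So $\chi+\eta\operatorname{Im}q$, the direction of the image,
is constant.} Thus $T$ is the map of an ordinary dispersing billiard on a flat surface.
In our coordinates its derivative is given by the usual formula
\[
dr_1=-\frac{\beta}{\cos\vf_1}\big[\cos\vf\,dr+\hat\tau(\hat\kappa\,dr+d\vf)\big],\qquad
d\vf_1=\hat\kappa_1dr_1-(\hat\kappa\,dr+d\vf).
\]
Here $\hat\kappa$ is $\kappa$ plus the outward normal component of $E$, while $\beta$
and $\hat\tau/\tau_E$ are smooth functions of $q_1-q_0$ equal to $1+\cO(\eta)$.

Fix a large $k_0$. The lines $|\vf|=\frac\pi2-k^{-2}$, $k\ge k_0$, cut the phase cylinder
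of each scatterer into open \emph{strips}. The one containing $\vf=0$ is the
\emph{central strip}, and is denoted by $H$. Let $\cS_0$ be the union of these lines and
$\partial M$, let $\cS_n=\bigcup_{j=0}^nT^{-j}\cS_0$, and let $d(x)$ be the distance from
$x$ to $\cS_0\cup T^{-1}\partial M$. Length is denoted by $|\cdot|$, and integrals over
curves are taken with respect to length.

We use the following facts, in which $\Lambda>1$ depends only on $K$. They can be found
in \cite[Chapters 4 and 5]{CM}; see \cite{Ch} for billiards with small forces and
\cite{DZ} for the uniformity of the constants. These sources work on a torus. However,
the proofs of the facts below follow curves from one collision to the next and use only
the bounds on curvatures and free flights. They involve no ergodicity or mixing.

\begin{enumerate}[(F1)]
\item \emph{Hyperbolicity and distortion.} There is a class of open arcs, the
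\emph{u-curves}, each a graph $\vf(r)$ in one strip with $\hat\kappa\le\vf'\le C$. It is
closed under taking subarcs, and it contains the \emph{diagonals}, that is the segments
of slope $2K$ in a strip. For a u-curve $W$ let $\cP_n=\cP_n(W)$ be the set of components
of $W\setminus\cS_n$, called \emph{$n$-atoms}. If $P\in\cP_n$ then $T^nP$ is a u-curve.
The expansion of $T^n$ along $P$ is at least $c\Lambda^n$, and its logarithms at two
points $x,y$ differ by at most $C|T^nx-T^ny|^{1/3}$. For $n=1$ the expansion is
comparable to $1/\cos\vf(Tx)$, and $|TP|\le C|P|^{1/2}$. By the formula for the
derivative, the assertions for $n=1$ hold also if $W$ is a segment in $H$ with slope in
$[0,\infty]$.
\item \emph{Singularities.} Inside each cylinder, $T^{-1}\partial M$ consists of at most
$C$ curves with slopes in $[-C,-c]$. Each point of $\cS_n$ inside a strip lies on a
continuous decreasing graph which is contained in $\cS_n$ and crosses the strip.
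\item \emph{Growth.} $\sum_{P\in\cP_n(W)}|P|/|T^nP|\le C(\theta^n+|W|)$.
\item \emph{Leaves.} The leaves are disjoint, avoid all the $\cS_n$, and are images of
u-curves under $\vf\mapsto-\vf$. They are precisely the components of the sets
$T^{-n}V\setminus\cS_n$, with $V$ a leaf. Let $r^s(x)$ be the distance along the leaf
$W^s(x)$ from $x$ to its nearer end, and $r^s(x)=0$ if $x$ lies on no leaf.
Then\footnote{The second bound says that an end of $W^s(x)$ either falls on
$\cS_0\cup T^{-1}\partial M$ at some time $j<n$, or is mapped by $T^n$ to an end of
$W^s(T^nx)$.}
\begin{equation}\label{eq:size}
\begin{split}
r^s(x)&\ge c\inf_{j\ge0}\Lambda^jd(T^jx),\\
r^s(x)&\ge c\min\Big\{\Lambda^nr^s(T^nx),\ \min_{j<n}\Lambda^jd(T^jx)\Big\}.
\end{split}
\end{equation}
\item \emph{Absolute continuity.} The map obtained by sliding along the leaves from a
u-curve $W$ to another one has, where it is defined, a Jacobian in $[c,C]$. The
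logarithm of the Jacobian varies by at most $C\theta^n$ on each $n$-atom of $W$.
\end{enumerate}

Time reversal gives the unstable manifolds $W^u(x)$ and their size $r^u(x)$. They are
u-curves, and $T^{-n}W^u(x)$ is an $n$-atom of $W^u(T^{-n}x)$. The integral of
$\hat\kappa$ around a scatterer is $2\pi$, while it is less than $\pi$ over the
$r$-projection of a u-curve or of a leaf. So two such projections intersect in an arc,
and a u-curve meets a leaf at most once.

\begin{lemma}\label{lem:basic}
The following statements, and their time reversals, hold.
\begin{enumerate}[(a)]
\item On each u-curve the sets $\{d\circ T^j<t\}$ and $\{r^s<t\}$ have length at most
$Ct$. The second bound holds also on each segment in $H$ with length at most $1$, slope
in $[0,\infty]$ and distance at least $Ct$ from $\partial H$. Moreover
$\area\{x\in H:r^s(x)<t\}\le Ct$.
\item For $f\ge0$,
$\int_Hdx\int_{W^s(x)}f(x,y)\,dy\le C\int_Hdy\int_{W^s(y)}f(x,y)\,dx$.
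\item Suppose that two leaves in $H$ are defined over a closed arc $I$ of values of $r$,
and are joined over $I$ by an arc of a u-curve which avoids $\cS_n$. Then the closed
region between them over $I$ avoids $\cS_n$.
\item There is $L\le C$ such that, among any $L$ consecutive collisions, one lies in a
central strip.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By (F2) and transversality, $\{d<t\}$ has length at most $Ct$ on each u-curve. Apply
this to the curves $T^jP$ and use (F1) and (F3). Summing over $j$ with the help of
\eqref{eq:size} gives the bound for $r^s$. For a segment, the term $j=0$ is again
controlled by transversality. The other terms are controlled by the bound for the
u-curves $TP$, $P\in\cP_1$, because at most $C$ of them lie in strips of a given index
$k$, so that $\sum|P|/|TP|\le C+C\sum k^{-2}$. The area bound follows by slicing $H$
into diagonals.

(b) Slice $H$ into diagonals in both variables and use (F5).

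(c) Otherwise the graph given by (F2) passes through the region. It cannot meet the two
leaves, so it stays between them over all of $I$. Then it meets the joining arc.

(d) A collision outside the central strips changes the direction by at most
$2k_0^{-2}$, and there are at most $K^2+1$ collisions in time $K$. If none of them is
central, $k_0$ is large and $\eta_0$ is small, the trajectory stays closer than $K^{-1}$
to a segment of length $K$. This contradicts Assumption \ref{ass:horizon}.
\end{proof}

On a u-curve let $\zeta_n$ be the function equal to $|T^nP|^{-1/2}$ on each $P\in\cP_n$.
Note that $\zeta_n\ge c$. Applying (F3) to $T^mP$, and then Jensen's inequality, we get
for $P\in\cP_m$
\begin{equation}\label{eq:zeta}
\int_P\zeta_{m+n}^2\le C\int_P(\theta^n\zeta_m^2+1),\qquad
\int_P\zeta_{m+n}\le C_0\int_P(\theta^n\zeta_m+1).
\end{equation}
We fix $\delta=[2L(C_0+1)]^{-2}$.

\subsection{The states}\label{sec:states}
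On a torus one magnet is enough, since mixing brings every curve to it. Here we need many
magnets, and we must show that they are connected uniformly in the table.

Let $\ve^{-1}$ be a large integer. Divide each central strip $H$ by a regular grid into
$\ve^{-1}\times\ve^{-1}$ closed rectangles, the \emph{boxes}. For a u-curve $W$ let
$W^\circ$ be the set of points at distance at least $\ve$ from the ends of $W$ at which
$r^s\ge\ve$. Let $A$ be a large constant independent of $\ve$. Then the boxes have
diameter at most $A\ve$ and, by Lemma \ref{lem:basic}(a), $W^\circ$ meets each subarc of
$W$ of length $A\ve$.

Consider triples $a=(B,B',I)$, where $B,B'$ are boxes of $H$, and $I$ is a closed arc
with ends on the grid which contains the $A^3\ve$-neighbourhoods of the $r$-projections
of $B$ and $B'$. There are at most $C\ve^{-6}$ triples. Take the leaves which are defined
over all of $I$ and meet both $B$ and $B'$, and let $\Gamma_a$ be the union of their
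parts over $I$. We call $a$ a \emph{magnet} if $\area\Gamma_a\ge\ve^7$. Observe that
\begin{equation}\label{eq:triple}
\begin{gathered}
\text{if $x\in B$ and $y\in B'$ lie on one leaf and $r^s(x),r^s(y)\ge A^4\ve$,}\\
\text{then $x,y\in\Gamma_{(B,B',I)}$ for some $I$.}
\end{gathered}
\end{equation}

A u-curve $W$ \emph{crosses} the magnet $a$ if it has a point within $3A\ve$ of
$B\cup B'$ and at distance at least $A^2\ve$ from the ends of $W$. By transversality, $W$
then meets each leaf of $\Gamma_a$ within $CA\ve$ of this point. In particular
$W\cap\Gamma_a\subset W^\circ$, and the projection of $W\cap\Gamma_a$ is at distance at
least $\ve$ from the ends of $I$. The maximal diagonal $U_a$ through the centre of $B'$
crosses $a$, because $B'$ is at distance at least $cA^3\ve$ from $\partial H$.

Call a point \emph{sturdy} if $r^s,r^u\ge A^4\ve$ there, and call a box \emph{good} if
the sturdy points fill at least half of it. By Lemma \ref{lem:basic}(a), at most
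$C\ve^{-1}$ boxes of $H$ are bad. Each good box $B$ gives a magnet $a_B=(B,B,I)$, with
$I$ minimal. We \emph{join} two good boxes $B,B'$ in each of the following cases:
\begin{enumerate}[(i)]
\item they touch;
\item some triple $(B,B',I)$ is a magnet;
\item the points $x\in B$ for which $W^u(x)$ contains a point $y\in B'$, with
$r^u(x),r^u(y)\ge A^4\ve$, have area at least $\ve^7$.
\end{enumerate}
The next lemma is a uniform substitute for local ergodicity.

\begin{lemma}\label{lem:giant}
For each small $\sigma>0$ and all $\ve\le\ve(\sigma,K)$, the graph of the good boxes of
$H$ has a connected component $\cG$ which covers all of $H$ except an area $\sigma$.
\end{lemma}
\begin{proof}
Suppose not. Then there are $\ve_k\to0$, tables, fields, central strips $H_k$ and unions
$F_k$ of components such that $\sigma\le\area F_k\le\area H_k-\sigma$. By (i), the
boundary of $F_k$ in $H_k$ lies on the boundaries of the bad boxes, so its length is at
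most $C$. Cut $H_k$ along $r=0$ and regard it as a rectangle in the plane. Along a
subsequence the rectangles converge and $\Id_{F_k}\to\Id_F$ in $L^1$, where $F$ has
finite perimeter and is neither null nor full in the limiting rectangle. By De Giorgi's
theorem \cite[Theorem 3.59]{AFP} there are an interior point $o$ and a line through $o$,
bounding half-planes $\Pi$ and $\Pi'$, such that in the disc of radius $3t$ about $o$ the
set $F$ differs from $\Pi$ by an area $o(t^2)$. Let $\gamma$ be small. Fix a small $t$
such that, for all large $k$, the set $F_k$ differs from $\Pi$ in this disc by an area
less than $\gamma^2t^2$.

Assume first that the line has slope in $[0,\infty]$. Let $R\subset\Pi$ be the rectangle
of height $\gamma t$ whose base is the segment of the line with centre $o$ and length
$t$. The leaves are uniformly transversal to the line. So there is a constant $C'$ such
that, if $x\in R$ and $r^s(x)\ge2C'\gamma t$, then $W^s(x)\cap\Pi'$ contains an arc $V_x$
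of length $\gamma t$ within distance $C'\gamma t$ of $x$ along the leaf. We discard three
subsets of $R$.
\begin{itemize}
\item The points with $r^s<2C'\gamma t$. Their area is at most $C\gamma^2t^2$, by Lemma
\ref{lem:basic}(a) applied to the segments parallel to the base.
\item The points outside $F_k$. Their area is at most $\gamma^2t^2$.
\item The points $x$ for which $V_x$ is covered by $F_k$ and the bad boxes. For large $k$
these sets fill an area at most $2\gamma^2t^2$ of the half-disc in $\Pi'$. By Lemma
\ref{lem:basic}(b) such points $x$ have area at most $C\gamma^2t^2$.
\end{itemize}
If $\gamma$ is small, an area $\gamma t^2/2$ remains. Each remaining point lies in a box
$B\subset F_k$, and its leaf meets a good box $B'\not\subset F_k$, with
$r^s\ge C'\gamma t\ge A^4\ve_k$ at both places. By \eqref{eq:triple}, one of the
corresponding sets $\Gamma_{(B,B',I)}$ has area at least
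$c\gamma t^2\ve_k^6>\ve_k^7$. So $B$ and $B'$ are joined, a contradiction.

If the slope is negative, the same argument with unstable manifolds produces two boxes
joined by (iii).
\end{proof}

The \emph{states} over a scatterer are the magnets $(B,B',I)$ with $B'\in\cG$. Say that
two scatterers \emph{face} each other if the shortest segment between them is at distance
more than $(4K)^{-1}$ from all the other scatterers.

\begin{lemma}\label{lem:cover}
One can choose $\sigma$, and then $\ve$, depending only on $K$, so that the following
holds.
\begin{enumerate}[(a)]
\item Each u-curve of length at least $\delta$ in a central strip crosses a state.
\item If two scatterers face each other, there are boxes $B,B'$ in their respective
components $\cG$ such that the sturdy points $x\in B$ for which $Tx$ is a sturdy point of
$B'$ have area at least $\ve^7$.
\end{enumerate}
\end{lemma}
\begin{proof}
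(a) For $t=c\delta$, the points of the middle third of the curve at which $r^s\ge2t$ have
length at least $\delta/6$. By (F5), and slicing into diagonals, the arcs of length $t$
issuing from these points along their leaves cover an area at least $c\delta^2$. If
$\sigma$ is small, half of it lies in boxes of $\cG$. By \eqref{eq:triple}, for small
$\ve$ there is then a magnet $(B,B',I)$ such that $B'\in\cG$ and $B$ meets the middle
third. The curve crosses it.

(b) The trajectories close to the shortest segment give a set of area at least $c$ in one
central strip which is mapped into the other. On this set $T$ changes areas by a bounded
factor. For small $\sigma$ and $\ve$, on half of it both $x$ and $Tx$ are sturdy and lie
in boxes of the components $\cG$. There are only $\ve^{-4}$ pairs of boxes.
\end{proof}

From now on $\ve$ is fixed, and constants may depend on it. Each scatterer carries at
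least one and at most $C$ states, so the states can be labelled as in Section
\ref{sec:model}. By (F5), $|U_a\cap\Gamma_a|\ge c$. We define $Q_a$ to be the law of the
leaf through a point chosen uniformly in $U_a\cap\Gamma_a$.

\subsection{Decomposition of densities}
For $P\in\cP_n$ put $P^\circ=T^{-n}((T^nP)^\circ)$. Although $\Gamma_a$ meets a u-curve in
a Cantor set, most atoms either miss $\Gamma_a$ or have all of $P^\circ$ inside it. We
call $P$ \emph{spoiled} for $a$ if it meets $\Gamma_a$ and $P^\circ\not\subset\Gamma_a$.

\begin{lemma}\label{lem:spoiled}
On each u-curve the $n$-atoms spoiled for $a$ have total length at most $C\theta^n$.
The sets $P\setminus\Gamma_a$, where $P$ ranges over the $n$-atoms meeting $\Gamma_a$,
also have total length at most $C\theta^n$.
\end{lemma}
\begin{proof}
We may assume that $n$ is large. Let $k=\lfloor n/2\rfloor$. In each $k$-atom $P'$
consider the smallest subarc containing $P'\cap\Gamma_a$, which we call its hull. At most
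two $n$-atoms meet the hull without being contained in it, and each has length at most
$C\Lambda^{k-n}|P'|/|T^kP'|$. By (F3) all such atoms together have length at most
$C\Lambda^{k-n}$. It remains to consider the $n$-atoms contained in a hull.

Let $y\notin\Gamma_a$ belong to a hull. It lies between two leaves of $\Gamma_a$, and by
Lemma \ref{lem:basic}(c) the region between them over $I$ avoids $\cS_k$. If the leaf of
$y$ were defined over all of $I$, it would separate these two leaves and would therefore
meet $B$ and $B'$. This is impossible, as $y\notin\Gamma_a$. So either $y$ has no leaf, or
its leaf ends in the region, at a point outside $\cS_k$. In both cases (F4) gives
\begin{equation}\label{eq:short}
r^s(T^ky)\le C\Lambda^{-k}.
\end{equation}
By \eqref{eq:size}, $d(T^jy)\le C\Lambda^{-j}$ for some $j\ge k$. By Lemma
\ref{lem:basic}(a) the points with this property have length at most $C\Lambda^{-k}$,
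which proves the second claim.

Suppose now that $y\in P^\circ$ with $P\in\cP_n$. Then $r^s(T^ny)\ge\ve$, so
\eqref{eq:short} and the second bound in \eqref{eq:size} allow us to take $j<n$. The curve
$T^jP$ avoids $\cS_1$, and by (F2) so does the open coordinate rectangle that it spans. By
bounded distortion $T^jy$ is at distance at least $c|T^jP|$ from the ends of $T^jP$. Hence
$|T^jP|\le Cd(T^jy)\le C\Lambda^{-j}$, and $d\circ T^j\le C\Lambda^{-j}$ on all of $P$.
Another application of Lemma \ref{lem:basic}(a) proves the first claim.
\end{proof}

Let $P\in\cP_l(W)$, and let $T^lP$ cross the state $b$. We denote by $\gamma_{P,b}$ the
probability density on $P$ under which the leaf of $T^lx$ has law $Q_b$. By (F1) and (F5),
\begin{equation}\label{eq:gamma}
\gamma_{P,b}\le C_1|P|^{-1}\Id_{P^\circ}.
\end{equation}
For a function $g$ on $W$ define the seminorm
\[
\err_m(g)=\inf_f\Big\{\sum_{P\in\cP_m}|P|\sup_{P^\circ}|g-f|
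+\sup_{n\ge m}\int_W|g-f|\,\zeta_n\Big\},
\]
where $f$ ranges over the functions constant on the $m$-atoms. We claim that
\begin{equation}\label{eq:errgamma}
\err_{l+k}(\gamma_{P,b})\le C\theta^k\qquad(k\ge0).
\end{equation}
Indeed, on each $(l+k)$-atom let $f$ be one of the nonzero values of $\gamma_{P,b}$, or
zero if there is none. By (F1) and (F5), $|\gamma_{P,b}-f|\le C\theta^k/|P|$ where
$\gamma_{P,b}>0$, and everywhere $|\gamma_{P,b}-f|\le C/|P|$. Since $|T^lP|\ge\ve$, Lemma
\ref{lem:spoiled} applied to $T^lP$ shows that the first term in the seminorm, and also
$\int|\gamma_{P,b}-f|$, are at most $C\theta^k$. For the second term use the
Cauchy--Schwarz inequality and the bound $\int_P\zeta_n^2\le C|P|$ from \eqref{eq:zeta}.

Fix $\vartheta\in(0,1)$ such that \eqref{eq:zeta} and \eqref{eq:errgamma} hold with
$\theta=\vartheta$. For $g\ge0$ put
\[
\|g\|_m=\int_Wg\,\zeta_m+\sup_{k\ge0}\vartheta^{-k}\err_{m+k}(g).
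\]
Fix also $l_0\ge1$ such that $|T^lV|<\ve$ for each leaf $V$ and each $l\ge l_0$.

\begin{lemma}\label{lem:decomp}
Each $g\ge0$ on a u-curve with $\|g\|_0<\infty$ can be written, almost everywhere, as
\[
g=\sum_{l\ge l_0}\sum_{P\in\cP_l}\sum_bt_{P,b}\,\gamma_{P,b},\qquad t_{P,b}\ge0,
\]
where $b$ ranges over the states crossed by $T^lP$. The coefficients with $l>n$ add up to
at most $Ce^{-cn}\|g\|_0$.
\end{lemma}
\begin{proof}
Approximating $g$ by a nonnegative function constant on the $m$-atoms, we get from
\eqref{eq:zeta}
\[
\int g\,\zeta_{m+n}\le C_0\vartheta^n\int g\,\zeta_m+C_0\int g+C\err_m(g).
\]
Use this on the two halves of a time interval. The result is
\begin{equation}\label{eq:LY}
\|g\|_{m+n}\le C\vartheta^{n/2}\|g\|_m+C_0\int g,\qquad
\err_{m+n}(g)\le\vartheta^n\|g\|_m .
\end{equation}

Suppose that $\|g\|_m\le Z\int g$, with $Z\ge2$. By \eqref{eq:LY}, for all
$n\ge m+l_0+C\log Z$ we have $\|g\|_n\le(C_0+1)\int g$, and $\err_n(g)$ is as small a
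multiple of $\int g$ as we wish. By Lemma \ref{lem:basic}(d), for one of the first $L$
such $n$ the atoms $P$ with $T^nP$ in a central strip carry a fraction $1/L$ of $\int g$.
The atoms with $|T^nP|<\delta$ carry at most a fraction $\delta^{1/2}(C_0+1)=1/(2L)$. By
Lemma \ref{lem:cover}(a), the $n$-atoms $P$ for which $T^nP$ crosses some state $b(P)$
therefore satisfy
\[
\sum_P|P|\inf_{P^\circ}g\ge\frac1{2L}\int g-C\err_n(g)\ge\frac1{4L}\int g .
\]
In view of \eqref{eq:gamma} we can subtract from $g$ a nonnegative combination of the
$\gamma_{P,b(P)}$, of total mass exactly $\min\{\frac12,\frac1{4LC_1}\}\int g$, and be left
with a function $g'\ge0$. By \eqref{eq:errgamma}, $\|g'\|_n\le C\int g'$, with $C$
independent of $Z$.

Now iterate. After a first delay of order $\log(2+\|g\|_0/\int g)$, a fixed fraction of the
remaining mass is removed at least once in every $C$ steps. This gives the decomposition,
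and the tail bound if $c$ is small.
\end{proof}

\subsection{The network}
\begin{proof}[\bfseries Proof of Theorem \ref{thm:renewal}]
\emph{The pieces.} Let $g_a$ be the uniform probability density on $U_a\cap\Gamma_a$. By
\eqref{eq:errgamma} with $l=0$ we have $\|g_a\|_0\le C$. Call a pair $(P,b)$
\emph{allowed} if $P\in\cP_l(U_a)$ with $l\ge l_0$, the curve $T^lP$ crosses $b$, and
$\gamma_{P,b}$ vanishes outside $\Gamma_a$. We want every allowed pair to be used. So we
first set aside
\[
g'_a=c\sum_{l\ge l_0}\vartheta^{2l}\sum_{(P,b)\text{ allowed},\ P\in\cP_l}|P|\,\gamma_{P,b}.
\]
For small $c$, \eqref{eq:gamma} gives $g'_a\le g_a/2$. Using \eqref{eq:errgamma} for
$l\le m$ and \eqref{eq:gamma} for $l>m$, we find $\err_m(g_a')\le C\vartheta^m$. Applying
Lemma \ref{lem:decomp} to $g_a-g'_a$, we obtain $g_a=\sum t_{P,b}\gamma_{P,b}$ with
exponential tails. Since $|T^lP|\ge\ve$ implies $|P|\ge c_l$ by (F1),
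\begin{equation}\label{eq:allowed}
t_{P,b}\ge c_l\quad\text{for each allowed pair with }P\in\cP_l .
\end{equation}

Given a leaf with law $Q_a$, meeting $U_a$ at $x'$, select the pair $(P,b)$ with
probability $t_{P,b}\gamma_{P,b}(x')/g_a(x')$. The itinerary of $P$ up to time $l$ defines a
piece from $a$ to $b$. Given the pair, $x'$ has density $\gamma_{P,b}$, so the leaf of
$T^lx'$ has law $Q_b$. This defines $\fP_a$ and proves (a), as well as (d) except for
\eqref{eq:lift}.

\emph{The renewal times.} Slice $M_v$ into maximal diagonals. In the strips of index $k$
the density of $e^{-E\cdot v}\mu$ on them is Lipschitz and satisfies $\|g\|_0\le Ck^{-2}$.
Select a first pair $(P,b)$ by Lemma \ref{lem:decomp}, put $n_0=l$ and $Y_0=b$, and then
continue by the rule just given. Let $\cF_k$ be generated by the diagonal and the first
$k+1$ pairs. By Lemma \ref{lem:basic}(c), sliding within a magnet from one u-curve to
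another preserves the relation of lying in the same $n$-atom. By induction, $\cF_k$
determines the $n_k$-atom of $x$. The atoms shrink to points, so (e) follows. We note also
that
\begin{equation}\label{eq:core}
T^{n_k}x\in\Gamma_{Y_k}.
\end{equation}
This is clear for $k=0$. For $k\geq1$ it holds because $T^{n_k}x$ and the point $T^lx'$
above lie on one leaf, at distance less than $\ve$.

\emph{The weights.} Run this construction with $x$ distributed according to the whole of
$\mu$. Let $\pi^n_a$ be the measure of the event that $n_k=n$ and $Y_k=a$ for some $k$.
Since $\mu$ is invariant, $\pi_a^n\le\mu(M_{z(a)})\le Ce^{E\cdot z(a)}$. Let $\pi$ be a
pointwise limit point of the Ces\`aro averages of $\pi^n$.\footnote{Take the
lexicographically largest limit point, and in all the previous finite choices take the
first possibility in a fixed order. Then the network is a measurable function of the
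table.} For a bounded leaf function $f$ supported in $M_v$, we split according to the last
renewal up to time $n$:
\[
\int f\,d\mu=\int f\circ T^n\,d\mu
=\sum_a\sum_{k\le n}\pi_a^{n-k}\,\fE_a\big[\Id_{\{l>k\}}f(T^kx)\big]
+\cO_{f,v}\big(n^2e^{C\eta n-cn}\big).
\]
The terms with a given $k$ add up to $\cO_{f,v}((1+k)^2e^{C\eta k-ck})$. For small $\eta_0$
dominated convergence gives \eqref{eq:lift}. Splitting $\pi_b^n$ in the same way gives
$\pi p=\pi$.

\emph{Links.} It remains to prove (c) and the lower bound in (b). Say that a point $y$ is
\emph{attached} to the state $(B,B',I)$ if it is within $A\ve$ of $B\cup B'$ and
$r^u(y)\ge A^4\ve$. Say that the states $b,b'$ are \emph{linked} if there are $j\in\{0,1\}$
and a set $X$ of area at least $\ve^7$ in a central strip such that, for each $x\in X$,
$W^u(x)$ has a point attached to $b$ and $W^u(T^jx)$ has a point attached to $b'$. We claim
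that in this case there is a state $a$ with
\begin{equation}\label{eq:link}
\pi_a\ge ce^{E\cdot z(b)},\qquad p(a,b)\ge c,\qquad p(a,b')\ge c .
\end{equation}

To prove the claim, place the origin at $z(b)$. Given $a$ and $l$, consider the points of
$\Gamma_a$ which lie in an $l$-atom of their own unstable manifold spoiled for $a$. By Lemma
\ref{lem:spoiled} and Lemma \ref{lem:basic}(a),(b), their area is at most
$Ct+C\theta^l/t$ for each $t>0$, so it is exponentially small in $l$. At most $Cl^2$ states
are within reach in $l$ steps, and near them $e^{E\cdot q}\le Ce^{C\eta l}$. Hence there are
a constant $N\ge l_0$ and a set $X'\subset X$, with $\mu(X')\ge c$, with the following
property. If $x\in X'$, $l\ge N$ and $T^{-l}x\in\Gamma_a$, then neither the $l$-atom nor the
$(l+1)$-atom of $W^u(T^{-l}x)$ containing $T^{-l}x$ is spoiled for $a$.

The trajectories which are in $X'$ at time $n$ and have no renewal in $[n-N-N',n-N]$ have
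measure at most $o(1)+C\sum_{k>N'}(N+k)^2e^{C\eta(N+k)-ck}$ as $n\to\infty$. For a large
constant $N'$ this is less than $\mu(X')/2$. By \eqref{eq:core}, and averaging in $n$,
\[
\sum_{l=N}^{N+N'}\ \sum_{a:\ \Gamma_a\cap T^{-l}X'\ne\emptyset}\pi_a\ \ge\ \frac{\mu(X')}2 .
\]
So there are $a$, $l\le C$ and $x\in X'$ with $\pi_a\ge c$ and $T^{-l}x\in\Gamma_a$. Put
$V=W^u(x)$. The atom $T^{-l}V$ is not spoiled, so $T^{-l}(V^\circ)\subset\Gamma_a$. Slide this
set to $U_a$. By Lemma \ref{lem:basic}(c) it lands in a single $l$-atom $P$. Thus $T^lP$
meets the leaf of each point of $V^\circ$, within $\ve$ of that point. Now $V$ has a point
attached to $b$, and $V^\circ$ meets each subarc of $V$ of length $A\ve$. It follows that
$T^lP$ crosses $b$. Moreover $V$ crosses $b$, so each leaf of $\Gamma_b$ passes through
$V^\circ$. Hence $\gamma_{P,b}$ is carried by the points obtained by sliding, and these belong
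to $\Gamma_a$. So $(P,b)$ is allowed, and $p(a,b)\ge c$ by \eqref{eq:allowed}. The same
argument with $T^jx$ and $l+j$ gives $p(a,b')\ge c$. This proves \eqref{eq:link}.

\emph{Conclusion.} A state $(B,B',I)$ is linked to $a_{B'}$, and also to $a_B$ if $B\in\cG$:
take for $X$ the sturdy points of the box. In particular each state $b$ is linked to some
state, and \eqref{eq:link} gives $\pi_b\ge\pi_ap(a,b)\ge ce^{E\cdot z(b)}$. If $B,B'\in\cG$
are joined by (i) or (iii), then $a_B$ and $a_{B'}$ are linked. If they are joined by (ii),
both are linked to a common state. So any two states over one scatterer are connected by at
most $C$ links. By Lemma \ref{lem:cover}(b) the same is true for two scatterers which face
each other. Finally, suppose that two scatterers at distance $s$ do not face each other. Then
a third one comes within $(4K)^{-1}$ of the shortest segment between them, and by Assumption
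\ref{ass:geom} it is at distance at most $s-(2K)^{-1}$ from each of the two. Induction on $s$
proves (c).
\end{proof}

\section{Proofs: Steady state}\label{sec:steady}
In this section $E=\eta e$ with $|e|=1$ and $0<\eta\le\eta_0$. We call $e\cdot y$ the
\emph{level} of a point $y\in\bR^2$.

\subsection{Energy estimates}
Let $\sP$ be the Markov operator of the chain. Its adjoint $\sP^*$ in $\ell^2(\pi)$ moves
backwards along the pieces, with probabilities $p^*_\alpha=w_\alpha/\pi_b$. Put
\[
\cE(f,g)=\sum_\alpha w_\alpha(f(a)-f(b))\,g(a),\qquad
\cD(f)=\sum_{a\sim b}e^{E\cdot z(a)}(f(a)-f(b))^2 .
\]
The difference between the values of $f$ at two points of a piece is a sum of at most $Cl$
differences between neighbours, all within distance $Cl$ of $z(a)$. On the other hand,
Theorem \ref{thm:renewal}(a),(b) gives for small $\eta_0$
\begin{equation}\label{eq:count}
\sum_{\alpha:\ |z(a)-v|\le Cl}w_\alpha\,e^{cl}\le Ce^{E\cdot v}.
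\end{equation}
So weighted sums of differences along pieces are bounded by the corresponding sums over
neighbours, with a gain $e^{-cn}$ if only pieces with $l>n$ are counted.

Write $\bar g_k=\frac12(g(v_k)+g(v_{k+1}))$. By \eqref{eq:lift} and \eqref{eq:reversal},
\begin{equation}\label{eq:zero}
\sum_\alpha w_\alpha\sum_{k<l}(f(v_k)-f(v_{k+1}))\,\bar g_k
=\sum_{v,v'}\mu[v,v'](f(v)-f(v'))\frac{g(v)+g(v')}2=0 .
\end{equation}
This is how time reversal enters. Combining it with $\pi p=\pi$, we can write $\cE$ in terms
of differences alone:
\begin{equation}\label{eq:sector}
\begin{split}
\cE(f,g)=\sum_\alpha w_\alpha\Big[&(f(a)-f(b))(g(a)-g(v_0))+(f(b)-f(v_l))(g(v_l)-g(v_0))\\
&+\sum_{k<l}(f(v_k)-f(v_{k+1}))(g(v_0)-\bar g_k)\Big].
\end{split}
\end{equation}
Indeed, by \eqref{eq:zero} the two sides differ by
$\sum_\alpha w_\alpha[(f(a)-f(v_0))g(v_0)-(f(b)-f(v_l))g(v_l)]$, which vanishes since $\pi$ is
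invariant.

\begin{lemma}\label{lem:energy}
For each table the following holds.
\begin{enumerate}[(a)]
\item $\cE(f,f)\ge c\cD(f)$ and $\cE(f,g)^2\le C\cD(f)\cD(g)$ for $f,g\in\ell^2(\pi)$.
\item If $a\sim b$, the chain started at $a$ visits $b$ within $C$ steps with probability at
least $1/4$.
\item $\sum_np^n(a,a)\le C\eta^{-2}$ and, for $n\ge1$,
\[
\fP_a\big(e\cdot(z(Y_n)-z(a))\le c\eta n\big)\le Cn^2e^{-c\eta^2n}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) We have $\cE(f,f)=\frac12\sum_\alpha w_\alpha(f(a)-f(b))^2$, so the first bound follows
from Theorem \ref{thm:renewal}(b),(c). The second follows from \eqref{eq:sector},
\eqref{eq:count} and the Cauchy--Schwarz inequality.

(b) Place the origin at $z(b)$. Let $R$ be a large constant, $\eta_0\le R^{-1}$ and
$\lambda=R^{-3}$. The function $G=\pi_b^{-1}(\lambda+1-\sP)^{-1}\Id_b$ satisfies
$\lambda\la G,g\ra_\pi+\cE(G,g)=g(b)$ for all $g\in\ell^2(\pi)$. Taking $g=G$ gives
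$\lambda\|G\|^2+c\cD(G)\le G(b)$. Next take $g=(1-\log(1+|z|)/\log R)_+$, for which
$\|g\|\le CR$ and $\cD(g)\le C/\log R$. By (a), $1\le CG(b)/\log R$. Since
$|G(a)-G(b)|\le CG(b)^{1/2}$, for large $R$ we have $G(a)\ge G(b)/2$. But $G(a)/G(b)$ is the
$\fP_a$-mean of $(1+\lambda)^{-n}$, where $n$ is the time of the first visit to $b$.

(c) Choose a unit vector $y\in\bZ^2$ with $E\cdot y\ge\eta/2$. In $\ell^2(\bZ^2,e^{E\cdot v})$
we have $\|f(\cdot+y)\|\le e^{-\eta/4}\|f\|$, hence $\|f(\cdot+y)-f\|\ge c\eta\|f\|$. With (a)
this gives $\cE(f,f)\ge c\eta^2\|f\|^2$ in $\ell^2(\pi)$. As $\sP$ is positive, its numerical
radius is at most $1-c\eta^2$. By the power inequality for the numerical radius \cite{Pe},
$\|\sP^n\|\le2e^{-c\eta^2n}$. Therefore
\[
p^n(a,b)\le Ce^{E\cdot(z(b)-z(a))/2}\,e^{-c\eta^2n}.
\]
Both claims follow, because $|z(Y_n)-z(a)|\le Cn$ outside an event of probability $Ce^{-cn}$.
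\end{proof}

\subsection{Entropy production}\label{sec:entropy}
Let $\nu_0$ be the law of $Y_0$ under $\fP$, or a point mass at a state with $z=0$. For
$0<\lambda\le\eta^3$ consider the occupation measure and its density,
\[
\nu=\nu_\lambda=\lambda\sum_{k\ge0}(1-\lambda)^k\nu_0\sP^k,\qquad u=\nu/\pi .
\]
Since $\nu\ge(1-\lambda)^n\nu\sP^n$, Lemma \ref{lem:energy}(b) gives
\begin{equation}\label{eq:harnack}
0<u(a)\le Cu(b)\qquad(a\sim b).
\end{equation}
The mean displacement in one step is $V=\sum_\alpha u(a)w_\alpha(v_l-v_0)$. By
\eqref{eq:zero} it depends only on the differences of $u$:
\begin{equation}\label{eq:current}
V=\sum_a\pi_a\,(\mathsf ju)(a),\qquad
(\mathsf jf)(a)=\sum_{\alpha\text{ from }a}p_\alpha\sum_{k<l}(f(a)-\bar f_k)(v_{k+1}-v_k).
\end{equation}

\begin{lemma}\label{lem:entropy}
We have
\[
\cD(\sqrt u)\le C\eta^2,\qquad \sum_{a\sim b}e^{E\cdot z(a)}|u(a)-u(b)|\le C\eta,\qquad
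|V|\le C\eta .
\]
\end{lemma}
\begin{proof}
By the Cauchy--Schwarz inequality the sum in the middle is at most $C\cD(\sqrt u)^{1/2}$. By
\eqref{eq:current} and \eqref{eq:count} so is $|V|$. Next use the inequality
$(\sqrt s-\sqrt t)^2\le s\log(s/t)-s+t$ and the invariance of $\pi$:
\[
c\,\cD(\sqrt u)\le\sum_\alpha w_\alpha u(a)\log\frac{u(a)}{u(b)}
=(\nu-\nu\sP)(\log u)=\frac\lambda{1-\lambda}(\nu_0-\nu)(\log u).
\]
Here $\log u=\log\nu-E\cdot z+\cO(1)$. The term $-E\cdot z$ contributes exactly $E\cdot V$.
Moreover $\nu_0(\log\nu)\le0$, and $-\nu(\log\nu)\le C\log\lambda^{-1}$ because
$\nu(|z|)\le C/\lambda$. Consequently
\[
c\,\cD(\sqrt u)\le E\cdot V+C\lambda\log\lambda^{-1}\le C\eta\,\cD(\sqrt u)^{1/2}+C\eta^2,
\]
and the lemma follows.
\end{proof}

\begin{proof}[\bfseries Proof of Theorem \ref{thm:every}]
Start from any $M_v$, as in Theorem \ref{thm:renewal}(e). Almost surely
$n_{k+1}-n_k=\cO(\log k)$, and for large $k$ the $k$th renewal occurs at a physical time
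between $ck$ and $Ck$. So the lower bound follows from Lemma \ref{lem:energy}(c) and the
Borel--Cantelli lemma. For the upper bound, cut the chain into blocks with independent
geometric lengths of mean $\lambda^{-1}$, where $\lambda=\eta^3$. Given the past, the
displacement over a block has bounded variance. By Lemma \ref{lem:entropy}, with the origin
moved to the start of the block, its mean is at most $C\eta/\lambda$ in norm. The strong law
for martingales, with Borel--Cantelli inside the blocks, gives
$\limsup_k|z(Y_k)|/k\le C\eta$.
\end{proof}

\subsection{The table ahead of the particle}
From now on we use Assumption \ref{ass:disorder}, and $\nu_0$ is the law of $Y_0$ under $\fP$.
A family of functions $\beta_v(\omega)$, $v\in\bZ^2$, is \emph{covariant} if
$\beta_v(\omega)=\beta_0(\omega-v)$. We write $\nu(\beta)=\sum_a\nu(a)\beta_{z(a)}$. The next
lemma says that the particle cannot spend much time in front of a rare configuration. Since
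the network is not local, independence will be applied only to the billiard itself.

\begin{lemma}\label{lem:fresh}
Let $0\le\beta\le1$ be covariant, and let $\beta_v$ depend only on the scatterers whose
barycentres have level at least $e\cdot v-R$, where $R\ge1$. Then, for each integer
$m\ge\eta^{-3}+CR\eta^{-1}$,
\[
\limsup_{\lambda\to0}\bE\,\nu_\lambda(\beta)\le Ce^{-c\eta^2m}+C\eta^{-2}m^2\,\bE\beta_0 .
\]
\end{lemma}
\begin{proof}
Put $\ell(v)=\lfloor e\cdot v-R-C'\rfloor$ with a large constant $C'$. For $\ell(v)>0$ let
$B_v$ be the event that the first point of the itinerary with level at least $\ell(v)$ lies
within distance $C'm$ of $v$. The number $\fP(B_v)$ depends only on the scatterers with level
at most $\ell(v)+C$, so it is independent of $\beta_v$.

We claim that, with $v=z(Y_k)$, we have $0<\ell(v)\le Ck$ and $B_v$ occurs, outside an event
of $\fP$-probability $Ce^{-c\eta^2m}+o(1)$ as $k\to\infty$, uniformly in the table. Indeed,
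by Lemma \ref{lem:energy}(c) and the exponential tails of the pieces, outside such an event
the following holds.\footnote{For $n\ge\eta^{-3}$ we have $\eta^2n\ge n^{1/3}$, so the
polynomial factors can be absorbed.} For each $j\le k-m$ the level of $z(Y_j)$ is at most
$e\cdot v-c\eta(k-j)$, and the piece from $Y_j$ has diameter at most $c\eta(k-j)/2$. The
itinerary up to time $n_0$ has diameter at most $c\eta k/2$. The last $m$ pieces have total
length at most $Cm$, and $|v|\le Ck$. By the choice of $m$, the level $\ell(v)$ is then first
reached during the last $m$ pieces, which proves the claim.

The event $B_v$ is decided by the time of the first visit of the chain to a state with
$z=v$. By the Markov property and Lemma \ref{lem:energy}(c), the expected number of visits to
these states on $B_v$ is at most $C\eta^{-2}\fP(B_v)$. Hence
\[
\frac1N\sum_{k<N}\fE\,\beta_{z(Y_k)}\le Ce^{-c\eta^2m}+o(1)
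+\frac{C}{\eta^2N}\sum_{v:\ 0<\ell(v)\le CN}\fP(B_v)\,\beta_v .
\]
At most $Cm^2$ of the events $B_v$ with a given value of $\ell(v)$ occur together. Take the
expectation $\bE$ and use independence. This gives the stated bound for the Ces\`aro
averages, and therefore for the Abel averages.
\end{proof}

\begin{proof}[\bfseries Proof of Proposition \ref{prop:steady}]
By translation invariance it suffices to start from $M_0$. Let $|\psi|\le1$, let
$\psi_n=\frac1n\sum_{j<n}\psi\circ T^j$, and let $\psi^+$ and $\psi^-$ be the upper and lower
limits of $\psi_n$. They are invariant leaf functions.

\emph{Existence of the limit.} We adapt the proof of the ergodic theorem in \cite{KW}. Fix
$\gamma>0$, and choose $n_\gamma$ so that $\psi_n$ varies by at most $\gamma$ on each leaf for
$n\ge n_\gamma$. Let $X_N$ be the set of points at which either $\psi_n<\psi^+-\gamma$ for all
$n\in[n_\gamma,N]$, or $\psi_n>\psi^-+\gamma$ for all these $n$. The sets $X_N$ decrease to
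the empty set. Let $X_N'$ be the union of the leaves contained in $X_N$. From each point of a
trajectory outside $X_N'$ there starts a stretch of length at most $N$ on which $\psi$ has
average at least $\psi^+-2\gamma$, and another on which it has average at most
$\psi^-+2\gamma$. Cover a long trajectory by stretches of the first kind and single visits to
$X_N'$. Then do the same with the second kind. Comparing the results, we get
\[
\psi^+-\psi^-\le4\gamma+C\liminf_{n\to\infty}\frac1n\sum_{j<n}\Id_{X_N'}(T^jx).
\]
Since $n_k\ge k$, and the lower Ces\`aro limit is at most the lower Abel limit, Fatou's lemma
gives
\begin{equation}\label{eq:KW}
\bE\,\fE(\psi^+-\psi^-)\le4\gamma
+C\limsup_{\lambda\to0}\bE\sum_a\nu_\lambda(a)\,\fE_a\sum_{k<l}\Id_{X_N'}(T^kx).
\end{equation}
Let $v=z(a)$. Treating the pieces with $l>n$ by their tails and the others by
\eqref{eq:lift}, we find
\[
\fE_a\sum_{k<l}\Id_{X_N'}(T^kx)\le Ce^{-cn}+C_n\,\mu_0\{x\in X_N:|z(x)-v|\le Cn\}.
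\]
Remove from the last set the points whose itinerary ever goes below the level $e\cdot v-R$. By
Lemma \ref{lem:energy}(c) and the tail bounds, their measure tends to zero as $R\to\infty$,
uniformly in the table. The measure $\beta^N_v$ of what is left is bounded and covariant, and
it depends only on the scatterers with level at least $e\cdot v-R-C_\psi$. Also
$\bE\beta_0^N\to0$ as $N\to\infty$. Apply Lemma \ref{lem:fresh}, and let $N$, $m$, $R$ and $n$
tend to infinity in this order. The last term in \eqref{eq:KW} tends to zero. As $\gamma$ is
arbitrary, $\psi^+=\psi^-$ almost surely.

\emph{The limit is constant.} Let $X=\{\psi^+>t\}$ and suppose that $\bE\,\fP(X)>0$. We show
that $\bE\,\fP(X)=1$. The function $h(a)=Q_a(X)$ is harmonic, so $h(a)\ge h(b)/4$ for
$a\sim b$, by Lemma \ref{lem:energy}(b). By Theorem \ref{thm:renewal}(e),
$h(Y_k)=\fP(X\,|\,\cF_k)\to\Id_X$.

Call $v$ \emph{favourable} if the points of $X\cap M_v$ whose itinerary never goes below the
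level $e\cdot v-R$ have $\mu_0$-measure at least $R^{-1}$. Fix $R$ so that this has positive
probability. Theorem \ref{thm:renewal}(e) shows that $h\ge c_R$ at some state within distance
$C_R$ of each favourable point. Let $\beta^N_v$ be the indicator of the event that no $v'$ with
$|v'-v|\le N$ and $e\cdot v'\ge e\cdot v$ is favourable. If $\beta^N_{z(a)}=0$ then
$h(a)\ge c_{R,N}$. So, outside $X$, we have $\beta^N_{z(Y_k)}=1$ for all large $k$, and
\[
1-\bE\,\fP(X)\le\limsup_{\lambda\to0}\bE\,\nu_\lambda(\beta^N).
\]
Now $\beta_v^N$ depends only on the scatterers with level at least $e\cdot v-R-C_\psi$, and
$\bE\beta_0^N\to0$ by the ergodic theorem. By Lemma \ref{lem:fresh} the right side tends to
zero as $N\to\infty$.
\end{proof}

\section{Proofs: Einstein relation}\label{sec:einstein}
This section proves Proposition \ref{prop:response}.

\subsection{Local equilibrium}
By \eqref{eq:harnack} the sum $Z=\sum_{v\in\bZ^2}u(v)e^{E\cdot v}$ lies in $[c,C]$. From now on
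we divide $u$ by $Z$, so that $\rho(v)=u(v)e^{E\cdot v}$ is a probability on $\bZ^2$. Lemma
\ref{lem:entropy} remains valid, and it gives
\begin{equation}\label{eq:flat}
\sum_v|\rho(v+y)-\rho(v)|\le C\eta|y|\qquad(y\in\bZ^2).
\end{equation}

\begin{lemma}\label{lem:loceq}
Let $\beta=\beta^E$ be covariant families, bounded uniformly in $E$, such that $\beta_v$
depends only on the scatterers within a fixed distance of $v$. Then
\[
\lim_{E\to0}\limsup_{\lambda\to0}\bE\Big|\sum_v\rho(v)\beta_v-\bE\beta_0\Big|=0 .
\]
\end{lemma}
\begin{proof}
By \eqref{eq:flat} we may replace $\beta_v$ by its average over a square of side
$\lceil\eta^{-1/2}\rceil$ at $v$, with an error $\cO(\eta^{1/2})$. Split the square into
boundedly many classes of independent variables. Hoeffding's inequality shows that this
average differs from $\bE\beta_0$ by more than $\gamma$ with probability at most
$C_\beta\exp(-c_{\beta,\gamma}/\eta)$. Apply Lemma \ref{lem:fresh} to the indicator of this
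event, with $m=\lceil2\eta^{-3}\rceil$, and use $\rho(v)\le C\nu(v)$. The resulting bound
tends to zero with $\eta$, for each $\gamma>0$.
\end{proof}

For a bounded leaf function $f$ put
\[
\Av(f)=\sum_au(a)\pi_a\,\fE_a\sum_{k<l}f(T^kx)
=\frac\lambda Z\,\fE\sum_{n_0\le n<n_G}f(T^nx),
\]
where $G\ge1$ is an independent geometric variable with mean $\lambda^{-1}$. In the first
expression replace $u(a)$ by $u(v_k)$. By \eqref{eq:count}, Lemma \ref{lem:entropy} and
\eqref{eq:lift},
\begin{equation}\label{eq:Av}
\Av(f)=\sum_v\rho(v)\,e^{-E\cdot v}\int_{M_v}f\,d\mu+\cO(\eta\sup|f|).
\end{equation}
In particular, $\Av(1)\to\bar\mu$ in the sense of Lemma \ref{lem:loceq}. In the second
expression $\lambda n_G$ is bounded in $L^2$. So Proposition \ref{prop:steady} gives, for fixed
$E$,
\begin{equation}\label{eq:AvDelta}
\lim_{\lambda\to0}\bE\big|\Av(\Delta)-\la\Delta\ra_E\Av(1)\big|=0 .
\end{equation}

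We can now prove the first assertion of Proposition \ref{prop:response}. Given $\psi$ and
$\gamma>0$, choose $n$, independent of $E$, such that $\psi\circ T^n$ differs by at most
$\gamma$ from its average $f$ over the leaves. As in \eqref{eq:AvDelta},
\[
\limsup_{\lambda\to0}\bE\big|\Av(f)-\la\psi\ra_E\Av(1)\big|\le C\gamma .
\]
On the other hand, apply \eqref{eq:Av} and then Lemma \ref{lem:loceq} with
$\beta_v=e^{-E\cdot v}\int_{M_v}\psi\circ T^n\,d\mu$. A finite trajectory without tangencies
depends continuously on $E$, so
$\bE\beta_0\to\bar\mu\la\psi\circ T^n\ra_0=\bar\mu\la\psi\ra_0$ by dominated convergence. Thus
$\limsup_{E\to0}|\la\psi\ra_E-\la\psi\ra_0|\le C\gamma$, as required.

\subsection{The Green--Kubo formula for a stationary network}
The networks need not converge as $E\to0$. We show here that all their possible limits have the
same conductivity.

In any network we can start the chain at $a$ and concatenate its pieces into a path. Define
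$\mu[v_0,\dots,v_n]$ to be the sum over $a$ of $\pi_a$ times the expected number of indices $k$,
smaller than the length of the first piece, such that the path is at $v_0,\dots,v_n$ at the
times $k,\dots,k+n$. For the networks of Theorem \ref{thm:renewal} this agrees with the earlier
definition, by part (d) of that theorem.

Consider a stationary random network, defined on a probability space with an ergodic action of
$\bZ^2$ and with expectation $\sE$. We call it \emph{admissible} if it satisfies Theorem
\ref{thm:renewal}(a)--(c) with $E=0$, if $\mu[v,v']=\mu[v',v]$ for all $v,v'$, and if for each
word the mean of $\mu[v_0,\dots,v_n]$ is the same as for the Lorentz gas at zero field. For a
stationary random function $f$ on the states put
\[
\sM f=\sE\sum_{z(a)=0}\pi_af(a),\qquad \|f\|^2=\sM|f|^2,\qquad
\|\nabla f\|^2=\sE\sum_{z(a)=0}\sum_{b\sim a}|f(b)-f(a)|^2 .
\]
The last quantity, as well as $f-\sP^*f$ and $\mathsf jf$, makes sense as soon as the gradient
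$\nabla f=(f(b)-f(a))_{a\sim b}$ is stationary and square integrable.

\begin{lemma}\label{lem:GK}
If an admissible network exists, then the limit $D_*$ in Proposition \ref{prop:response}
exists. Moreover, let $\Phi$ be a random function on the states of an admissible network, with
stationary square integrable gradient, such that $\sP^*\Phi=\Phi$. Define $y\in\bR^2$ by
$\sE(\Phi(v)-\Phi(0))=y\cdot v$ for $v\in\bZ^2$. Then
\[
\sM(\mathsf j\Phi)=-\bar\mu\,D_*y .
\]
\end{lemma}
\begin{proof}
\emph{Uniqueness.} Let $\cH$ be the closure of the gradients of the bounded stationary
functions. For such a function $g$ put $\cB(g,f)=\sM(g\,(f-\sP^*f))$. Then
\begin{equation}\label{eq:B}
\cB(g,g)\ge c\|\nabla g\|^2,\qquad|\cB(g,f)|\le C\|\nabla g\|\,\|\nabla f\| .
\end{equation}
The first bound is proved as in Lemma \ref{lem:energy}(a). For the second, write
$\pi_a(f-\sP^*f)(a)=\cE(\Id_a,f)$ by means of \eqref{eq:sector}, multiply by $g(a)$ and average.
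By stationarity the result is the mean of the terms with $v_0=0$ in formula \eqref{eq:sector}
for $\cE(g,f)$, and these involve only gradients. So $\cB$ extends to $\nabla g\in\cH$, and for
each $y$ there is at most one $\nabla\chi\in\cH$ such that $y\cdot z+\chi$ is
$\sP^*$-harmonic. Recall also that, for an ergodic action, each stationary square integrable
gradient on $\bZ^2$ with mean zero is a limit of gradients of bounded stationary
functions.\footnote{By the spectral theorem such a gradient is approximated by cutting off the
frequencies near zero; it has no component at zero, by ergodicity.} Since
$\Phi(a)-\Phi(z(a))$ is stationary, it follows that $\nabla(\Phi-y\cdot z)\in\cH$.

\emph{The resolvent.} Let $s=1-\lambda$, where in this proof $\lambda$ is just a small positive
number. From a state $a$ construct a path into the past, using the probabilities $p^*_\alpha$.
Let $\chi_s(a)$ be the mean of $-\sum_{n\ge1}s^n\Delta_{-n}$, where
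$\Delta_{-1},\Delta_{-2},\dots$ are the steps which precede the arrival at $a$. This is a
bounded stationary function with values in $\bR^2$. Conditioning on the last piece gives
\begin{equation}\label{eq:resolvent}
(1-\sP^*)(z+\chi_s)(b)=-\sum_{\alpha\text{ to }b}p^*_\alpha(1-s^l)\chi_s(a)+\cO(\lambda).
\end{equation}
Work with one component at a time, multiply by $\chi_s(b)$ and apply $\sM$. We have
$\lambda\le1-s^l\le\lambda l$ and
$2\chi_s(a)\chi_s(b)\ge\chi_s(b)^2-(\chi_s(a)-\chi_s(b))^2$. Therefore
\begin{equation}\label{eq:resenergy}
\cB(\chi_s,\chi_s)+\tfrac\lambda2\|\chi_s\|^2\le-\cB(\chi_s,z)
+C\lambda\big(\|\chi_s\|+\|\nabla\chi_s\|^2\big).
\end{equation}
By \eqref{eq:B}, $\|\nabla\chi_s\|$ and $\lambda^{1/2}\|\chi_s\|$ are bounded. So the right side
of \eqref{eq:resolvent} tends to zero. By uniqueness, $\nabla\chi_s$ converges weakly in $\cH$
to a limit $\nabla\chi$ such that $z+\chi$ is $\sP^*$-harmonic, and
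$\nabla\Phi=\nabla(y\cdot(z+\chi))$. The right side of \eqref{eq:resenergy} then tends to
$-\cB(\chi,z)=\cB(\chi,\chi)$. Since $\cB(g,g)^{1/2}$ is an equivalent Hilbert norm on $\cH$, we
conclude that
\begin{equation}\label{eq:strong}
\|\nabla\chi_s-\nabla\chi\|\to0,\qquad\lambda\|\chi_s\|^2\to0 .
\end{equation}

\emph{The current.} Choose a network, a piece $\alpha$ and an index $k<l$ with $v_k=0$, giving
them the weight $w_\alpha/\bar\mu$ with respect to the law of the network. Continue $\alpha$
into the future using $p$ and into the past using $p^*$. Let $\Delta_n$, $n\in\bZ$, be the steps
of this path, with $\Delta_0=v_{k+1}-v_k$. They form a stationary sequence. By admissibility its
law is that of $(\Delta\circ T^n)$ at equilibrium. The matrices
$\Xi_n=\la(\Delta\circ T^n)\otimes\Delta\ra_0$ are symmetric, by \eqref{eq:reversal} and
translation invariance.

Let $X_n$ consist of the network, the piece containing the step $\Delta_{-n}$ and the place of
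this step in the piece, all seen from the starting point of the step. Then $(X_n)$ is a
stationary Markov chain. The conditional mean of $\sum_{n\ge0}s^n\Delta_{-n}$ given $X_0$ is
\begin{equation}\label{eq:hs}
h_s(X_0)=\sum_{n=0}^ks^n\Delta_{-n}-s^k\chi_s(a).
\end{equation}
By translation invariance, $\sM(\mathsf jf)$ is $\bar\mu$ times the mean of
$(f(a)-\bar f_k)\Delta_0$. Take $f=y\cdot(z+\chi_s)$. The part of $\bar f_k$ coming from the
stationary function $\chi_s$ contributes nothing, because $\mu[v,v']$ is symmetric. For the
rest, \eqref{eq:hs} gives
\[
z(a)+\chi_s(a)-\tfrac12(v_k+v_{k+1})
=\tfrac12\Delta_0-h_s(X_0)+\cO\big(\lambda l^2+\lambda l|\chi_s(a)|\big).
\]
The functional $\sM(\mathsf jf)$ is continuous in $\nabla f$. Letting $s\to1$ we obtain
\begin{equation}\label{eq:GK}
\sM(\mathsf j\Phi)=-\bar\mu\lim_{s\to1}\Big(\tfrac12\Xi_0+\sum_{n\ge1}s^n\Xi_n\Big)y .
\end{equation}

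\emph{The variance.} Let $h_s'(X_0)$ be the conditional mean of $h_s(X_1)$ given $X_0$. Then
$\Delta_{-n}=h_s(X_n)-sh_s'(X_n)$, and so
\[
\sum_{n<N}\Delta_{-n}=\sum_{n<N}\big[h_s(X_{n+1})-h_s'(X_n)\big]
+h_s(X_0)-h_s(X_N)+\lambda\sum_{n<N}h'_s(X_n).
\]
By \eqref{eq:strong} and \eqref{eq:hs}, $\lambda^{1/2}h_s\to0$ in $L^2$, and $h_s(X_1)-h_s(X_0)$
converges in $L^2$. Hence the martingale differences in the brackets converge in $L^2$. Taking
$\lambda=1/N$, we see that $\sum_{n<N}\Delta_{-n}$ is a martingale with stationary increments,
up to an error $o(\sqrt N)$ in $L^2$. So its matrix $\Sigma_N$ of second moments, divided by
$2N$, converges. Since $|q_n-z\circ T^n|\le C$, this is the limit $D_*$. Finally,
\[
\sum_{N\ge1}s^N\Sigma_N=\frac{2s}{(1-s)^2}\Big(\tfrac12\Xi_0+\sum_{n\ge1}s^n\Xi_n\Big),
\]
so the matrices in \eqref{eq:GK} converge to $D_*$.
\end{proof}

\subsection{The limit of small fields}
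\begin{proof}[\bfseries End of the proof of Proposition \ref{prop:response}]
Take any sequence of fields $E=\eta e\to0$ along which $e$ converges to a vector $e_*$. It is
enough to show that $D_*$ exists and that $\la\Delta\ra_E/\eta\to D_*e_*$ along a subsequence.

For a word $\mathbf v$ starting at $0$ and for $R\in\bN$ consider the covariant family
\begin{equation}\label{eq:words}
\beta_v=\Big|R^{-2}\sum_{v'\in v+\{1,\dots,R\}^2}e^{-E\cdot v'}\mu[\mathbf v+v']
-\bE\,\mu[\mathbf v]\Big| .
\end{equation}
By Assumption \ref{ass:disorder}, $\bE\beta_0\le C_{\mathbf v}/R$. By a diagonal argument we can
choose $\lambda=\lambda(E)\le\eta^3$ so that, along the sequence, the conclusion of Lemma
\ref{lem:loceq} holds for all these families and, by \eqref{eq:AvDelta},
\begin{equation}\label{eq:choice}
\bE\Av(1)\to\bar\mu,\qquad\bE\Av(\Delta)=\la\Delta\ra_E\,\bE\Av(1)+o(\eta).
\end{equation}

Put $\Phi=-\eta^{-1}\log u$. By \eqref{eq:harnack} and Lemma \ref{lem:entropy},
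\begin{equation}\label{eq:L2}
\sum_{a\sim b}\rho(z(a))\,|\Phi(a)-\Phi(b)|^2\le C .
\end{equation}
If $z(a)$ and $z(b)$ are within distance $n$ of $v$, then \eqref{eq:harnack} and Taylor's formula
give
\begin{equation}\label{eq:taylor}
\frac{u(a)-u(b)}{\eta\,u(v)}=\Phi(b)-\Phi(a)
+\cO_n\big(\eta|\Phi(a)-\Phi(v)|^2+\eta|\Phi(b)-\Phi(v)|^2\big).
\end{equation}
By \eqref{eq:L2} the error has mean $\cO_n(\eta)$ when $v$ has law $\rho$.

\emph{The limiting network.} Choose a table with law $\bP$, and then a point $v$ with law $\rho$.
Translate the network and $\nabla\Phi$ by $-v$, and multiply $\pi$ by $e^{-E\cdot v}$. The result
is described by countably many real coordinates: the indicators of the states, the weights
$\pi_a$, the probabilities $p_\alpha$ and the components of $\nabla\Phi$. Each is bounded in
$L^2$, so along a subsequence they converge jointly in law. By \eqref{eq:flat} the limit is
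stationary. The tails of the pieces are uniformly exponential, so Theorem
\ref{thm:renewal}(a)--(c) passes to the limit, with $E=0$. For the same reason the weights of
the words converge, and they remain symmetric. We use $\sE$ and $\sM$ for the limiting law, which
need not be ergodic.

By dominated convergence $\bE\,\mu[\mathbf v]$ tends to its value at zero field. So, by our choice
of $\lambda$ and \eqref{eq:words}, in the limiting network the average of $\mu[\mathbf v+v']$ over
a square of side $R$ differs from this value by at most $C_{\mathbf v}/R$ in $L^1$. By the
ergodic theorem, almost every ergodic component of the limiting law is admissible. In particular
$D_*$ exists, by Lemma \ref{lem:GK}.

\emph{The limiting function.} It has three properties. First, for a unit vector $y\in\bZ^2$,
\[
0=\sum_v\big(\rho(v+y)-\rho(v)\big)
=\sum_v\rho(v)\Big(e^{\eta[e\cdot y-\Phi(v+y)+\Phi(v)]}-1\Big).
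\]
The exponent is bounded, by \eqref{eq:harnack}. Divide by $\eta$ and use \eqref{eq:L2}, which
also gives uniform integrability. We get
\begin{equation}\label{eq:slope}
\sE(\Phi(y)-\Phi(0))=e_*\cdot y .
\end{equation}

Second, $\sum_b\pi_b|u-\sP^*u|(b)=Z^{-1}\sum_b|\nu-\nu\sP|(b)\le C\lambda$. After division by
$\eta$ this gives
\[
\sum_v\rho(v)\sum_{z(b)=v}\Big|\sum_{\alpha\text{ to }b}p^*_\alpha\,
\frac{u(b)-u(a)}{\eta\,u(v)}\Big|\le C\eta^2 .
\]
By \eqref{eq:count} and Lemma \ref{lem:entropy}, omitting the pieces with $l>n$ changes the left
side by at most $Ce^{-cn}$. To the remaining pieces apply \eqref{eq:taylor}. Letting $E\to0$ and
then $n\to\infty$, we find that $\sP^*\Phi=\Phi$ in the limit, almost surely.

Third, by \eqref{eq:current},
\[
\frac{\Av(\Delta)}\eta
=\sum_v\rho(v)\sum_{z(a)=v}e^{-E\cdot v}\pi_a\,\frac{(\mathsf ju)(a)}{\eta\,u(v)} .
\]
The same truncation, together with \eqref{eq:taylor} and uniform integrability, shows that
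$\bE\Av(\Delta)/\eta\to-\sM(\mathsf j\Phi)$.

Now apply Lemma \ref{lem:GK} in each ergodic component. The vector $y$ in that lemma may depend on
the component, but $D_*$ does not, and by \eqref{eq:slope} the mean of $y$ is $e_*$. Therefore
$-\sM(\mathsf j\Phi)=\bar\mu D_*e_*$. By \eqref{eq:choice},
$\la\Delta\ra_E/\eta\to D_*e_*$.
\end{proof}

\end{document}
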